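\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Integral zero-cycles]{On the local-global principle for integral zero-cycles}
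\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Harpaz and Wittenberg, the local-global conjecture for
zero-cycles on proper varieties over number fields is compatible with
rationally connected fibrations over the line. We prove a fibration theorem
for integral zero-cycles on open varieties, with no restriction on the
boundary. It follows that the Brauer--Manin obstruction is the only obstruction
to the integral Hasse principle and to strong approximation for zero-cycles on
every smooth variety birational to projective space, or to a bundle of
quadrics, Severi--Brauer varieties or norm varieties over projective space.
This determines, up to finitely many exceptions, the degrees of the algebraic
integral points on these varieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field and let $\cU$ be a separated $\cO_k$-scheme of finite
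type whose generic fibre $U$ is smooth, quasi-projective and geometrically
integral. A closed point of $U$ is \emph{integral} if it has algebraic integer
coordinates, that is, if its closure in $\cU$ is finite over $\cO_k$. A
zero-cycle is integral if all its points are. By Rumely's theorem
(\cite{R}, \cite{MB}), integral points exist as soon as they exist over the
algebraic closure of every finite completion of $k$. Their degrees, however,
are restricted by class field theory. If there is an integral zero-cycle of
degree $\delta$, then there are local zero-cycles of degree $\delta$, integral
at the finite places, which are orthogonal to $\Br(U)$. The \emph{local-global
problem for integral zero-cycles} is whether this condition is sufficient.

For proper $U$ a positive answer was conjectured by Colliot-Th\'el\`ene,
Sansuc, Kato and Saito (\cite{CTS}, \cite{KaS}, \cite{CT}). Following
Salberger's work on conic bundles \cite{Sa} and many later contributions,
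Harpaz and Wittenberg \cite{HW} proved that the conjecture, in its form for
Chow groups, passes from the fibres of a rationally connected fibration over
$\bP^1$ to the total space. For open $U$ there are positive results on integral
points of homogeneous spaces (see e.g.\ \cite{CTX}), and the degrees of
integral points on the complement of a hypersurface in $\bP^n$ were studied by
Ern\'e \cite{Er}. To our knowledge the problem was open both for the complement
of a hypersurface and for affine conic bundles such as the Markoff surfaces.

In this paper we solve it for all $U$ birational to $\bP^n$, or to a bundle of
quadrics, Severi--Brauer varieties or norm varieties over $\bP^n$ (Corollary
\ref{examples} and Theorem \ref{SA}). Nothing is assumed about the model $\cU$
or about the boundary of $U$, which may be of log general type. The result is
derived from a fibration theorem (Theorem \ref{main}) for a birational property
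(R), which says that every ``reciprocity law'' on an open subset comes from its
Brauer group. We do not solve the problem for arbitrary $U$; that would include
the conjecture above. The main difference from the proper case is that the
Brauer group of an open fibre over a closed point $b$ involves characters of
class groups which vary with $b$ and do not come from the generic fibre. We use
Wiesend's class field theory (\cite{W}, \cite{KeS}) to show that the characters
which arise from a single reciprocity law fit together.

\section{Properties of zero-cycles on curves}

Throughout, varieties are smooth, quasi-projective and geometrically integral.
For a place $v$ of $k$ we write $U_v=U\times_kk_v$. For finite $v$, $\pi_v$ is
a uniformizer of $\cO_v$. The letter $S$ denotes a finite set of finite places.

\subsection{Approximation}
Let $C$ be an affine curve over $k$, with smooth completion $\overline C$ and
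reduced boundary $\partial=\overline C\setminus C$. For a field $K\supseteq k$,
let $H(C_K)$ be the group of zero-cycles on $C_K$ modulo the divisors of
functions equal to $1$ on $\partial$. It classifies line bundles on
$\overline C_K$ trivialized along $\partial$, and its degree zero part is
$J(K)$, where the generalized Jacobian $J$ is an extension of an abelian
variety by a torus. There is a homomorphism
$$\iota:\cO(\partial_K)^\times\to H(C_K),\qquad f|_\partial\mapsto[\dv f].$$

\begin{defn}
Let $z=\sum x_i$ be an effective zero-cycle on $U_v$, written with repetitions.
A \emph{perturbation} of $z$ is a cycle $\sum x_i'$, where $x_i'$ lies in a
prescribed small neighbourhood of $x_i$ in $U(k_v(x_i))$. The neighbourhoods
are always so small that $x_i'$ has the same residue field as $x_i$.
\end{defn}

The next three lemmas adapt arguments of Moret-Bailly \cite{MB} and Salberger
\cite{Sa}.

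\begin{lem}\label{open}
Let $v$ be finite and let $x$ be a closed point of $C_v$. There are $m\ge1$ and
a compact open subgroup $\cK_v\subseteq J(k_v)$ such that every element of
$[mx]+\cK_v$ is the class of a perturbation of $mx$ at which the class map is a
submersion.
\end{lem}

\begin{proof}
Let $n>\dim J$. The map from $C^n$ to the classes of degree $n$ is generically
smooth, and the trace $J(k_v(x))\to J(k_v)$ is a submersion. So the class map
is a submersion at perturbations of $nx$ arbitrarily close to $nx$. Such
perturbations cover a coset $c+\cK_v$ for which $c-[nx]$ lies in a compact open
subgroup, and hence has finite order modulo $\cK_v$. Take $m$ to be $n$ times
this order.
\end{proof}

\begin{lem}\label{approx}
Let $\lambda\in H(C)$. Let $T$ be a nonempty finite set of finite places,
outside which $(\overline C,\partial)$ has good reduction and $\lambda$ is the
class of an integral cycle. For $v\in T$, let $z_v$ be a cycle on $C_v$ of
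class $\lambda$, and let $\Sigma_v$ be a nonempty finite set of closed points
containing its support. Then there are effective cycles $e_v$ with support
$\Sigma_v$, of a common degree and independent of $\lambda$ and of the $z_v$,
with the following property. For every large $N$ there is a closed point $b$ of
$C$ which is integral outside $T$ and is a perturbation of $z_v+Ne_v$ at each
$v\in T$. Moreover, $b$ can be taken inert in any given connected finite
\'etale cover of $C$.
\end{lem}

\begin{proof}
Choose effective cycles $e_v$ with support $\Sigma_v$, each containing a cycle
$mx$ as in Lemma \ref{open}, and all having the degree of one global cycle. Let
$\cK_v$ be given by that lemma for $v\in T$, and put $\cK_v=J(\cO_v)$ for
$v\notin T$. The group $J(k)\prod\cK_v$ has finite index in the group of finite
adelic points of $J$, since abelian varieties are proper and tori have finite
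class number. For $v\notin T$ there are classes of every degree over $\cO_v$,
by Lang's theorem. Hence, after multiplying all $e_v$ by one integer, there is
$\varepsilon\in H(C)$ which lies in $[e_v]+\cK_v$ for $v\in T$ and extends over
$\cO_v$ for $v\notin T$.

For large $N$ and $v\in T$, the class $\lambda+N\varepsilon$ is therefore that
of a perturbation of $z_v+Ne_v$ in which the class map is a submersion on each
of three copies of $e_v$. Two equal points can be separated without changing
the class, by compensating in a copy which contains neither. So we may assume
that this perturbation is reduced.

For large $N$ the effective cycles of class $\lambda+N\varepsilon$ form an
affine space $E$ over $k$, namely the space of sections of a line bundle with
prescribed restriction to $\partial$. For $v\in T$ the perturbations of
$z_v+Ne_v$ contain a neighbourhood in $E(k_v)$ of the reduced one. For
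$v\notin T$ there are such sections over $\cO_v$, by Riemann--Roch, and their
divisors are integral. Strong approximation for $E$ gives a cycle $b$ which
satisfies all these conditions.

Finally, let $C'\to C$ be the given cover. The scheme of pairs in $E\times C'$
for which the cycle contains the image of the point is an affine space bundle
over $C'$, hence irreducible, and it is finite over $E$. Hilbert's
irreducibility theorem holds in the following form (\cite{Ek}, \cite{Mo}):
irreducibility of the fibre over a point of $E(k)$ is ensured by suitable
congruence conditions at finitely many places outside $T$. Adding these
conditions makes $b$ a closed point inert in $C'$.
\end{proof}

If $C$ is the complement in $\bA^1$ of the zeros of a monic separable
polynomial $g(t)$, and $A=k[t]/(g)$, then
\begin{equation}\label{line}
H(C_K)=\Z\times(A\otimes K)^\times,
\end{equation}
where the cycle of zeros of a monic polynomial $h$ has class
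$(\deg h,\,h\bmod g)$. In this case we can also control the real places.

\begin{lem}\label{real}
In Lemma \ref{approx}, suppose that $C\subseteq\bA^1$. For each real place $v$
let $R_v\subseteq C(k_v)$ be a finite set whose sum has class $\lambda$ in
$H(C_v)/2$. If $N$ is large and even, then $b$ can be chosen so that its real
points at $v$ form a perturbation of $R_v$.
\end{lem}

\begin{proof}
Let $h_0$ be the monic polynomial of a point given by Lemma \ref{approx}, and
let $n$ be its degree. All the conditions at finite places also hold for
$h=h_0+g^2q$, when $q$ lies in a suitable full lattice of polynomials of degree
at most $n'=n-2-2\deg g$. Put $r_v=\prod_{y\in R_v}(t-y)$. By assumption
$\deg r_v\equiv n\pmod 2$, and $h_0$ has the sign of $r_v$ at the real roots of
$g$. Take $q$ at bounded distance from $Mr_v(1+t^2)^{(n'-\deg r_v)/2}$ at every
real $v$, and let $M\to\infty$. On fixed neighbourhoods of $\pm\infty$ and of
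the real roots of $g$ we have $h_0r_v>0$ and $g^2qr_v\ge0$, so $h$ has no zero
there. On the remaining bounded set, $h/M$ converges together with its
derivative to a function whose zeros are simple and form the set $R_v$.
\end{proof}

\subsection{Integral models}
Let $v$ be finite, let $\cC$ be a regular projective model of $\overline C_v$
over $\cO_v$, and let $\cC^\circ\subseteq\cC$ be an open subscheme with generic
fibre $C_v$ and nonempty special fibre. In the next lemma, integrality refers
to $\cC^\circ$.

\begin{lem}\label{local}
{\rm(i)} Let $y$ be a closed point of $\cC$ near which $\cC\setminus\cC^\circ$
is a divisor with no vertical component. Let $E$ be a cycle on $C_v$ whose
points specialize to $y$, and let $h$ be a local equation at $y$ of its
closure. Let $h_y\in\cO(\partial_v)^\times$ be equal to $h$ at the points which
specialize to $y$, and to $1$ at the others. Then $[E]-\iota(h_y)$ is the class
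of an integral cycle. In particular, so is $\iota(h_y)$ when $h$ is a unit at
$y$.

{\rm(ii)} Suppose that the special fibre $W$ of $\cC^\circ$ is smooth and
irreducible. If a rational function $g$ on $W$ is close enough to $1$ at the
places at infinity of $W$, then $\dv g$ is the specialization of an integral
cycle whose class in $H(C_v)$ is zero.
\end{lem}

\begin{proof}
As $\cO_v$ is henselian, the vertical components of $\cC$ which do not meet
$\cC^\circ$ can be contracted \cite[6.7]{BLR}. In the resulting normal
projective model, the reduced complement $Z$ of $\cC^\circ$ is finite over
$\cO_v$. Let $R$ be the semilocal ring of the model at the closed points of
$Z$. Units of any quotient of $R$ lift to units of $R$.

(i) The contraction is an isomorphism near $y$, so the closure of $E$ is a
Cartier divisor and has an equation $f_0$ on $\Spec R$. The function equal to
$f_0/h$ on the connected component of $Z$ through $y$, and to $f_0$ on the
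others, is a unit on $Z$. Lift it to $u\in R^\times$. Then $f=f_0/u$ restricts
to $h_y$ on $\partial_v$, and $\dv f-E$ is integral.

(ii) The reduced special fibre is now the closure $\overline W$ of $W$. If $g$
is close enough to $1$, then $g$ on $\overline W$ and $1$ on $Z$ glue to a unit
on the closed subscheme $\overline W\cup Z$ of $\Spec R$. Lift it to
$f\in R^\times$ and take $\dv f$.
\end{proof}

\begin{lem}\label{bertini}
Let $\cY$ be a smooth projective $\cO_S$-scheme whose generic fibre is a
variety of dimension $r+1\ge2$. Let $\cD\subseteq\cY$ be a divisor, and let
$\cZ\subseteq\cY$ be a closed subscheme with finite reduced generic fibre. Fix
finitely many closed points $y\in\cZ\cap\cD$ at which $\cD$ is smooth over
$\cO_S$, and for each a plane $\Theta_y$ in the Zariski tangent space $T_y\cY$
which contains $T_y\cZ$. Then there is an intersection $\cC\supseteq\cZ$ of $r$
hypersurface sections whose generic fibre is a smooth geometrically connected
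curve, and which is regular at each $y$ with tangent space $\Theta_y$. At those
$y$ where $\cZ$ is flat, we may require that no vertical component of
$\cC\cap\cD$ passes through $y$.
\end{lem}

\begin{proof}
Let $I$ be the ideal of $\cZ$ and $\fm$ that of $y$. Choose
$g_1,\dots,g_r\in I_y$ whose differentials cut out $\Theta_y$. If $\cZ$ is flat
at $y$, then $\fm I_y$ defines only the point $y$ on the $r$-dimensional
special fibre of $\cD$. By prime avoidance we may then change the $g_i$ by
elements of $\fm I_y$ so that they form a system of parameters there. These
properties depend only on the $g_i$ modulo $\fm^aI_y$ for some $a$. By Serre
vanishing, the $r$-tuples of sections of $I(n)$ with these residues form, for
large $n$, a coset of a lattice in the corresponding $k$-vector space. This
coset is Zariski dense, so it contains a tuple which cuts out a smooth
geometrically connected curve over $k$, by Bertini's theorem for sections
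containing a subscheme \cite{AK}.
\end{proof}

\section{Reciprocity laws}

Fix a prime $\ell$ and put $\Lambda=\Q_\ell/\Z_\ell$. In this section and the
next, $\Br$ denotes the $\ell$-primary part of the Brauer group. For
$\beta\in\Br(U)$ and a closed point $x$ of $U_v$, let $\beta(x)\in\Lambda$ be
the invariant of the image of $\beta$ in $\Br(k_v(x))$. Functions on closed
points are extended linearly to cycles.

A \emph{Skolem datum} $\Omega$ on $U$ consists of a nonempty open Galois-stable
set $\Omega_v\subseteq U(\overline k_v)$ for each finite $v$, which for almost
all $v$ contains the integral points of a model of $U$. It is \emph{bounded} if
for almost all $v$ it contains no other points. We regard $\Omega_v$ as a set
of closed points of $U_v$. An \emph{$\Omega$-cycle} is a zero-cycle on $U$
which is supported on $\Omega_v$ at every finite $v$. The theorem of Rumely and
Moret-Bailly (\cite{R}, \cite{MB}) states that there is always a closed point
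which is an $\Omega$-cycle. We call it an \emph{$\Omega$-point}.

\begin{defn}
A \emph{reciprocity law} on $(U,\Omega)$ is a family $\phi$ of functions
$\phi_v:\Omega_v\to\Lambda$ such that:
\begin{itemize}
\item[(a)] for each finite $K/k_v$, the function
$x\mapsto[K:k_v(x)]\phi_v(x)$ is locally constant on $U(K)\cap\Omega_v$;
\item[(b)] for almost all $v$, $\phi_v$ vanishes on the integral points;
\item[(c)] $\sum_v\phi_v(z)=0$ for every $\Omega$-cycle $z$.
\end{itemize}
At archimedean $v$ we let $\Omega_v$ consist of all points, and put $\phi_v=0$.
The law is \emph{represented} by $\beta\in\Br(U)$ if $\beta=\phi_v$ on
$\Omega_v$ for all places $v$. A variety has property $(\mathrm R_\ell)$ if
every reciprocity law on every dense open subset is represented. It has
property (R) if it has $(\mathrm R_\ell)$ for all $\ell$.
\end{defn}

For example, $\Spec k$ has (R), since a family of local invariants with sum
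zero comes from $\Br(k)$.

\begin{lem}\label{curves}
Let $\phi$ be a reciprocity law on $(U,\Omega)$, and let $C\to U$ be a morphism
from an affine curve which meets every $\Omega_v$. Let $\lambda\in H(C)$. For
each finite $v$ let $z_v$ be a cycle on $C_v$ of class $\lambda$ whose points
map into $\Omega_v$, and suppose that $z_v$ is integral for almost all $v$.
Then $\sum_v\phi_v(z_v)=0$, where cycles are pushed forward to $U$.
\end{lem}

\begin{proof}
Apply Lemma \ref{approx} with $T$ large, with $\Sigma_v$ lying over $\Omega_v$,
and with $N$ killing all $\phi_v(e_v)$. Then
$\sum\phi_v(z_v)=\sum\phi_v(b)=0$.
\end{proof}

Note that (a) was used only to know that the pull-back of $\phi_v$ to $C_v$ is
unchanged by perturbing the points of $\Sigma_v$.

Let $\cD$ be a smooth divisor in a smooth $\cO_S$-scheme $\cX$, with $\ell$
invertible. Let $x$ be a local point outside $\cD$, integral on $\cX$, with
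residue field $K$ and specialization $\bar x$. If $s$ is a local equation of
$\cD$ at $\bar x$ and $\kappa_K$ is the residue field of $\cO_K$, put
$$x\cdot\cD=\ord_K(s(x))\,[\kappa_K:\kappa(\bar x)]\,\bar x\in Z_0(\cD).$$
We view $\chi\in H^1(\cD,\Lambda)$ as a function on $Z_0(\cD)$ by means of
Frobenius elements. By Chebotarev's theorem this function determines $\chi$. If
$\beta\in\Br(\cX\setminus\cD)$ has residue $\chi$, then functoriality of
residues gives (see \cite[\S2.4]{Ha})
\begin{equation}\label{eval}
\beta(x)=\chi(x\cdot\cD).
\end{equation}

\begin{lem}\label{formal}
{\rm(i)} A law on $U$ is represented if its restriction to a dense open subset
is. In particular, $(\mathrm R_\ell)$ is a birational invariant.

{\rm(ii)} If all laws on $U$ with bounded datum are represented, then all laws
on $U$ are.

{\rm(iii)} If $k'/k$ has degree prime to $\ell$ and $U_{k'}$ has
$(\mathrm R_\ell)$, then so does $U$.
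\end{lem}

\begin{proof}
(i) By (b) and \eqref{eval}, a class which represents the restriction has no
residues on $U$, so it lies in $\Br(U)$ by purity. It represents the law, since
every local point has a perturbation in the open subset.

(ii) Choose $S$ and a smooth model $\cU$ over $\cO_S$, with $\ell$ invertible,
such that for $v\notin S$ the integral points lie in $\Omega_v$ and $\phi_v$
vanishes on them. For finite $T\supseteq S$, replace $\Omega_v$ by the set of
integral points for $v\notin T$, and let $B_T$ be the set of classes which
represent the resulting law. These classes vanish on the integral points at
every $v\notin S$. So they have no residue along the fibres of $\cU$, and lie
in $\Br(\cU)$. The $\ell$-torsion of this group is a quotient of the finite
group $H^2(\cU,\mu_\ell)$, so its subgroups satisfy the descending chain
condition. The $B_T$ form a decreasing directed family of nonempty cosets, and
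hence have a common element.

(iii) Pull the law back to $k'$ by pushing cycles forward. If $\beta'$
represents the pull-back, then $\Cor_{k'/k}\beta'$ represents $[k':k]\phi$.
\end{proof}

We shall now show that a reciprocity law has residues, just as a Brauer class
does. Let $X$ be a projective variety, $D$ a divisor with simple normal
crossings, and $U=X\setminus D$. Let $X'$ and $D'$ be obtained from $X$ and $D$
by removing the singular locus of $D$. Let $\phi$ be a reciprocity law on $U$
with bounded datum $\Omega$. Choose $S$ so that $\ell$ is invertible in
$\cO_S$, the pair $(X,D)$ extends to a smooth projective $\cX$ with a relative
simple normal crossings divisor $\cD$, and for $v\notin S$ the set $\Omega_v$
consists of the integral points of $\cU=\cX\setminus\cD$ and $\phi_v=0$. Define
$\cX'$ and $\cD'$ in the same way as $X'$ and $D'$. Put $\Omega'_v=\Omega_v$
for $v\in S$. For $v\notin S$ let $\Omega'_v$ be the set of points of $U_v$
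which are integral on $\cX'$.

\begin{prop}\label{residue}
There is $\chi\in H^1(\cD',\Lambda)$ such that the formula
$\phi_v(x)=\chi(x\cdot\cD')$, for $v\notin S$, extends $\phi$ to a reciprocity
law on $(U,\Omega')$.
\end{prop}

For the proof we need higher class field theory in the following form. By a
\emph{curve on} a scheme we mean here the normalization of an integral closed
subscheme of dimension one.

\begin{lem}[Wiesend \cite{W}, Kerz--Schmidt \cite{KeS}]\label{wiesend}
Let $\mathcal V$ be a regular separated scheme, flat and of finite type over
$\Z$, and let $\psi:Z_0(\mathcal V)\to\Lambda$ be a homomorphism. Suppose that
on every curve $W$ on $\mathcal V$ it is given by a class
$\chi_W\in H^1(W,\Lambda)$. Then it is given by a class in
$H^1(\mathcal V,\Lambda)$.
\end{lem}

Indeed, we may assume that $\mathcal V$ is connected. Then $\psi$ and the
components at infinity of the $\chi_W$ define a continuous character of the
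class group of $\mathcal V$. By the main theorem of \cite{KeS}, the quotient of
this group by its identity component is $\pi_1^{ab}(\mathcal V)$. The resulting
character of $\pi_1^{ab}(\mathcal V)$ is continuous, since $\pi_1^{ab}(W)$ has
open image for some horizontal $W$ \cite[\S2]{KeS}.

\begin{proof}[Proof of Proposition \ref{residue}]
We may assume that $D\neq\emptyset$. All auxiliary curves will be obtained from
Lemma \ref{bertini} in $\cY=\cX\times\bP^N$. We write $\cD$ also for the
preimage of $\cD$ in $\cY$, and $s$ for a local equation of it on $\cX$. To
\emph{lift} a closed point $P$ of $X$ is to choose $N$ further affine
coordinates in $k(P)$. By weak approximation these can be prescribed
approximately at finitely many places of $k(P)$. Taking $N$ large, we use some
of them to keep apart any specializations which we want to be distinct. We
always include in $\cZ$ the closure of a lift of an $\Omega$-point. The part
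$C$ of the resulting curve which lies over $U$ is then affine and meets every
$\Omega_v$. We apply Lemma \ref{local} to a desingularization of its closure
over $\cO_v$ which leaves the regular points unchanged. Except in Step 4,
$\cC^\circ$ is the preimage of $\cU$.

\smallskip
\emph{Step 1: extension to $\Omega'$.}
Call $x,x'\in\Omega'_v\setminus\Omega_v$ \emph{congruent} if their residue
fields can be identified with one field $K$ so that the two maps
$\Spec\cO_K\to\cX'$ pull $\cD'$ back to the same ideal $(\pi_K^m)$ and agree
modulo this ideal. This is an equivalence relation, and a point is congruent to
its perturbations. Let $z$ be an $\Omega'$-cycle whose local coefficients have
sum zero on each congruence class. We claim that $\sum_{v\in S}\phi_v(z)=0$.

Write $z=\sum\pm P_j$, with repetitions. Arrange the local components of the
$P_j$ which lie outside $\Omega$ in congruent pairs $x,x'$ of opposite signs.
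For each pair put
$$R=\{(a,a')\in\cO_K^2:a\equiv a'\bmod\pi_K^m\}\cong\cO_K[t]/(t(t-\pi_K^m)).$$
This ring is open in $\cO_K^2$. Lift the $P_j$ to distinct points so that, at
each pair, the new coordinates lie in $R$ and generate it over $\cO_v$, and so
that different pairs have different specializations $y$. Let $\tilde z$ be the
lifted cycle. The closure of a lifted pair $\tilde x,\tilde x'$ is $\Spec R$,
which has embedding dimension $2$. So Lemma \ref{bertini} gives a curve through
$\tilde z$ such that $\cC$ is regular at each $y$ and $\cC\cap\cD$ has no
vertical component there.

Let $h,h'$ be local equations of $\tilde x,\tilde x'$ at $y$. The ideals
$(h,s)$ and $(h',s)$ are equal, being the kernel of one and the same map to
$\cO_K/\pi_K^m$. Hence $h/h'$ agrees on $s=0$ with a unit at $y$. By Lemma
\ref{local}(i), $\tilde x-\tilde x'$ has the class of an integral cycle. Thus
$\tilde z$ has the class of an integral cycle at every $v\notin S$, and Lemma
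\ref{curves} with $\lambda=[\tilde z]$ proves the claim.

By the claim, $z\mapsto-\sum_{v\in S}\phi_v(z)$ factors through a subgroup of
the free abelian group on the congruence classes. Since $\Lambda$ is divisible,
it extends to the whole group. This defines $\phi_v$ on
$\Omega'_v\setminus\Omega_v$ so that (b) and (c) hold for $\Omega'$. We do not
yet know (a), but $\phi_v$ is invariant under perturbation. So Lemma
\ref{curves} applies to cycles whose points lying outside $\Omega$ have the
same residue fields as their images in $U_v$.

\smallskip
\emph{Step 2: dependence on the intersection cycle.}
Let $\bar x$ be a closed point of $\cD'$ above $v$, and let $K_0/k_v$ be
unramified with residue field $\kappa(\bar x)$. The points $x_0$ with residue
field $K_0$ and $x_0\cdot\cD'=\bar x$ are all congruent. Put
$\psi(\bar x)=\phi_v(x_0)$. We claim that
\begin{equation}\label{psi}
\phi_v(x)=\psi(x\cdot\cD')\qquad(v\notin S,\ x\in\Omega'_v).
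\end{equation}
We use the following observation. Suppose that $\cC$ is regular at $y$ and that
$\cC\cap\cD$ is regular and horizontal there. If a cycle $E$ specializes to $y$
and has intersection number zero with $\cD$, then its local equation agrees on
$s=0$ with a unit. So $E$ has the class of an integral cycle, and $\phi_v(E)=0$
provided that Lemma \ref{curves} applies.

Let $x$ have residue field $K$ and specialize to $\bar x$. Suppose first that
$\ord_Ks(x)=1$. After a perturbation, $s(x)$ generates $K$ over $k_v$. Take
$y=(\bar x,0)$ and a plane $\Theta_y$ on which $ds$ and $d\pi_v$ are
independent. The completed local ring of $\cC$ at $y$ is then $\cO_{K_0}[[s]]$.
Its points $s=s(x)$ and $s=\pi_v$ have the same residue fields as their images,
which are congruent to $x$ and to $x_0$. The observation gives
$\phi_v(x)=[\kappa_K:\kappa(\bar x)]\psi(\bar x)$, which is \eqref{psi}. In
particular (a) holds near every $K$-point with $\ord_Ks=1$, and Lemma
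\ref{curves} applies to such points as well.

For general $x$ we may assume, after a perturbation, that $x$ is a component of
a closed point of $U$. Lift this point so that, near the specialization $y$ of
the lift $\tilde x$, its closure over $\cO_v$ is $\Spec\cO_K$. Apply Lemma
\ref{bertini} with $ds\ne0$ on $\Theta_y$. Then $\cC\cap\cD$ is regular and
horizontal at $y$. A lift of its uniformizer with no vertical zero cuts out a
point $\tilde x_1$ with $\tilde x_1\cdot\cD=y$. The image of $\tilde x_1$
satisfies \eqref{psi} by the first case. The observation, applied to
$\tilde x-\ord_K(s(x))\tilde x_1$, proves \eqref{psi} for $x$. It follows that
the extended $\phi$ is a reciprocity law.

\smallskip
\emph{Step 3: horizontal curves.}
Let $W$ be a horizontal curve on $\cD'$ with generic point $d$, and let
$w_0\in W$ be a closed point. Lift $d$ so that its closure has local ring
$\cO_{W,w_0}$ at the point $y$ below $w_0$. Take $\cC$ through this closure,
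with $ds\ne0$ on $\Theta_y$. Then $\cC$ is regular at $y$, and $\cC\cap\cD$
coincides with $W$ near $y$. The same then holds at the points below all finite
places $w$ of $k(d)$ outside a finite set $T$, where $T$ contains the finite
places not on $W$ and $w_0\notin T$.

Let $u\in k(d)^\times$ be close to $1$ at the places of $T$. Extend it by $1$
to the rest of $\partial$, and put $\lambda=\iota(u)$. At a place $v$ we have
$\lambda=\sum_{w|v}\iota(u_w)$, where $u_w$ is the component of $u$ at $w$. If
$w\notin T$, then by Lemma \ref{local}(i), $\iota(u_w)$ is the class of
$\ord_w(u)\tilde x_1$ plus an integral cycle, with $\tilde x_1$ as in Step 2.
On this cycle $\phi_v$ has the value $\ord_w(u)\psi(w)$. If $w\in T$, then by
Lemma \ref{open}, $\iota(u_w)$ is the class of a difference $e'-e$, where $e$
lies over $\Omega_v$ and $e'$ is a perturbation of it. On this cycle $\phi_v$
vanishes. Lemma \ref{curves} now gives
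$$\sum_{w\notin T}\ord_w(u)\psi(w)=0.$$
So $\psi$ is a ray class character outside $T$. By class field theory it is
given there by a Galois character of $k(d)$ unramified outside $T$. By
Chebotarev's theorem this character does not depend on $w_0$. Hence $\psi$ is
given on all of $W$ by a class in $H^1(W,\Lambda)$.

\smallskip
\emph{Step 4: vertical curves.}
Let $W$ be a curve on $\cD'$ above a place $v$, and let $w_0\in W$. Use the
extra coordinates to embed a neighbourhood of $w_0$ in $\cY$, and include its
closure in $\cZ$. Let $\Theta_{w_0}$ be spanned by the tangent line of $W$ and
a vector on which neither $ds$ nor $d\pi_v$ vanishes. In the regular local ring
$\cO_{\cC,w_0}$, both $s$ and $\pi_v$ lie in the ideal of $W$ and not in the
square of the maximal ideal. So each of them generates the ideal of $W$. We can
therefore choose $\cC^\circ$ so that its special fibre is a neighbourhood
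$W^\circ$ of $w_0$ in $W$ and is the pull-back of $\cD'$. By Lemma
\ref{local}(ii), Lemma \ref{curves} with $\lambda=0$, and \eqref{psi}, we have
$\psi(\dv g)=0$ for all $g$ close to $1$ at the places at infinity of
$W^\circ$. Class field theory and variation of $w_0$ show, as in Step 3, that
$\psi$ is given on $W$ by a class in $H^1(W,\Lambda)$.

Lemma \ref{wiesend} now supplies $\chi$.
\end{proof}

\section{A fibration theorem}

Our main result is the following.

\begin{thm}\label{main}
Let $X$ be a projective variety over $k$, and let $f:X\to\bP^1$ be a dominant
morphism with rationally connected geometric generic fibre. Suppose that for
all but finitely many closed points $b$, the fibre $X_b$ has {\rm(R)} whenever
it has a point over every completion of $k(b)$. Then $X$ has {\rm(R)}.
\end{thm}

The hypothesis is unchanged by birational modifications of $X$. By Lemma
\ref{formal} and resolution of singularities, it suffices to represent a law
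$\phi$ with bounded datum $\Omega$ on $U=X\setminus D$ in the following
situation. The divisor $D$ has simple normal crossings, $B=f(U)$ is open in
$\bA^1$, and over $B$ the map $f$ is smooth and $D$ has relative simple normal
crossings. Let $\chi$ be given by Proposition \ref{residue}. From now on we may
shrink $B$, and $U$ with it, by Lemma \ref{formal}(i); the datum need not stay
bounded. Let $F=k(t)$, and let $\eta=\Spec F$ be the generic point of $B$.

The proof uses two lemmas. Part (i) of the first is Harari's specialization
theorem, and part (ii) is an analogue of it in degree three.

\begin{lem}\label{special}
Let $\xi\in H^3(X'_\eta,\Lambda(1))$. After shrinking $B$, there are a finite
subgroup $\Gamma\subseteq\Br(f^{-1}(B))$ and a connected finite \'etale cover
of $B$ such that, for every closed point $b$ inert in this cover:
\begin{itemize}
\item[(i)] $\Gamma$ surjects onto the cokernel of $\Br(k(b))\to\Br(X_b)$;
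\item[(ii)] if $\xi\ne0$, then its specialization
$\xi_b\in H^3(X'_b,\Lambda(1))$ is nonzero.
\end{itemize}
\end{lem}

\begin{proof}
For (i) see \cite{Ha} and \cite[\S4]{HW}. For (ii), let $R^q$ be the higher
direct images of $\Lambda(1)$ from $X'$ to $B$. They are direct limits of
locally constant sheaves and commute with base change. Since $X\setminus X'$
has codimension at least two in every fibre, purity and rational connectedness
show that $R^1=0$, and that the stalk of $R^2$ is an extension of the finite
group $\Br(X_{\bar\eta})$ by $\Pic(X_{\bar\eta})\otimes\Lambda$. As
$\Pic(X_{\bar\eta})$ is finitely generated, the Galois group of $F$ acts on
this stalk through a finite quotient. Also $H^3(F,\Lambda(1))=0$ by Faddeev's
exact sequence, because $H^3(L,\Lambda(1))$ and $H^2(L,\Lambda)$ vanish for
every number field $L$.

Suppose that $\xi\ne0$. If its image in $H^0(F,R^3)$ is nonzero, it stays
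nonzero at every $b$. Otherwise the Leray spectral sequence shows that $\xi$
has a nonzero image in $H^1(F,R^2)$. This image is inflated from a finite
Galois group through which the action on $R^2$ factors. If $b$ is inert in the
corresponding cover, then the Galois group of $k(b)$ surjects onto this group.
Inflation is injective on $H^1$, so $\xi_b\ne0$. Finally, take a cover which
dominates the covers needed for (i) and (ii).
\end{proof}

Let $\mathbf A$ be the group of families $z=(z_v)$, indexed by the finite and
real places, where $z_v$ is a cycle on $U_v$ supported on points $x\in\Omega_v$
with $k_v(x)=k_v(f(x))$, and $z_v$ is integral for almost all $v$. We write
$\phi(z)=\sum\phi_v(z_v)$ and $\beta(z)=\sum\beta(z_v)$. Put
$$\mathbf H=\sideset{}{'}\prod_{v\text{ finite}}H(B_v)\times
\prod_{v\text{ real}}H(B_v)/2,$$
the product being restricted with respect to the classes of integral cycles.
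Let $\mathbf G\subseteq\mathbf A$ be the preimage of $H(B)$ under
$f_*:\mathbf A\to\mathbf H$.

\begin{lem}\label{lift}
Let $z\in\mathbf G$. Fix finitely many classes in $\Br(U)$ and a connected
finite \'etale cover of $B$. Then there are a closed point $b\in B$, inert in
this cover, and an adelic point $(x_w)$ of $U_b$ over $k(b)$, lying in
$\Omega$, on which $\phi$ and the given classes have the same total values as
on $z$.
\end{lem}

\begin{proof}
Let $\lambda=f_*z\in H(B)$. Choose $T$ as in Lemma \ref{approx}, so large that
outside $T$ the cycles $z_v$ are integral, the law and the classes vanish on
integral points, and every integral point of $B_v$ lifts to an integral point
of $U_v$ with the same residue field. The last condition holds for large $T$ by
the Lang--Weil estimates and Hensel's lemma.

For $v\in T$ choose a nonempty finite set $\tilde\Sigma_v$ of points of the
kind allowed in $\mathbf A$, containing the support of $z_v$, and put
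$\Sigma_v=f(\tilde\Sigma_v)$. For real $v$, perturb the real points which have
odd coefficient in $z_v$ so that their images are distinct, and let $R_v$ be
the set of these images. Apply Lemmas \ref{approx} and \ref{real} with $N$
sufficiently divisible. Then $Ne_v=f_*\tilde e_v$ for a cycle $\tilde e_v$
supported on $\tilde\Sigma_v$ such that $z_v+\tilde e_v$ is effective and
$\tilde e_v$ is killed by $\phi_v$ and by the given classes. Since $f$ is
smooth, the perturbation $b$ of $f_*(z_v+\tilde e_v)$ lifts to a perturbation
$\sum_{w|v}x_w$ of $z_v+\tilde e_v$. The real points of $b$ lift in the same
way. At the other finite places take integral lifts, and at the complex places
arbitrary ones.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $b$ be any point given by Lemma \ref{lift}; such points exist, as we may
take $z=0$. The fibre $X_b$ has points everywhere locally, so it has (R). The
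extended law of Proposition \ref{residue} restricts to a law on $U_b$, which is
therefore represented by some $\beta_b\in\Br(U_b)$. By \eqref{eval} and
Chebotarev's theorem, the residue of $\beta_b$ along $D'_b$ is the restriction
of $\chi$.

Let $\xi$ be the image of $\chi$ in the last term of the Gysin sequence
$$H^2(U_\eta,\Lambda(1))\to H^1(D'_\eta,\Lambda)\to H^3(X'_\eta,\Lambda(1)).$$
The same sequence on the fibre shows that $\xi_b=0$ for all $b$ as above. Since
$b$ can be taken inert in any given cover, Lemma \ref{special}(ii) gives
$\xi=0$. So, after shrinking $B$, there is $\beta_0\in\Br(U)$ whose residue
along the part of $D'$ over $B$ is $\chi$.

Now let $\Gamma$ and the cover be as in Lemma \ref{special}(i). Let
$z\in\mathbf G$ be orthogonal to $\Gamma$, and apply Lemma \ref{lift} to $z$,
with the classes $\beta_0$ and $\Gamma$. The class $\beta_b-\beta_0|_{U_b}$ has
no residues on $X_b$. It is therefore the sum of some $\gamma_b\in\Gamma$ and a
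class from $\Br(k(b))$. By reciprocity for $k(b)$,
$$(\phi-\beta_0)(z)=\sum_w(\beta_b-\beta_0)(x_w)=\sum_w\gamma_b(x_w)
=\gamma_b(z)=0.$$
Since $\Gamma$ is finite, it follows that $\phi-\beta_0$ agrees on $\mathbf G$
with a single $\gamma\in\Gamma$.

Thus $\phi-\beta_0-\gamma$ induces a character $\theta$ of the subgroup
$f_*\mathbf A+H(B)$ of $\mathbf H$, which is trivial on $H(B)$. Its kernel is
open in $\mathbf H$. Indeed, at each finite place it contains an open subgroup
by Lemma \ref{open}, and it contains the product of the groups of integral
classes over all places outside a finite set, because there integral points
lift to $U$. Extend $\theta$ to a character $\mathbf H/H(B)\to\Lambda$. In terms
of \eqref{line}, its restrictions to the factors $\Z$ are the local invariants
of a class $c\in\Br(k)$. Its restriction to the other factors is an id\`ele
class character of finite order of $A$, that is, a class
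$\theta_A\in H^1(A,\Lambda)$. Let $a$ be the image of $t$ in $A$ and put
$$\alpha=c+\Cor_{A/k}(\theta_A,\,a-t)\in\Br(B).$$
By local class field theory, $\alpha(y)=\theta([y])$ for every closed point $y$
of $B_v$. Hence $\beta_0+\gamma+f^*\alpha$ agrees with $\phi_v$ at all points
$x\in\Omega_v$ of $U_v$ with $k_v(x)=k_v(f(x))$. Every point has a perturbation
of this kind, so this class represents $\phi$.
\end{proof}

Call a variety \emph{locally soluble} if it has a point over every completion.
This is a birational condition. By a \emph{general fibre} of a map we mean a
fibre over a closed point of some fixed dense open subset of the target.

\begin{cor}\label{base}
Let $X\to Y$ be a dominant morphism of varieties whose geometric generic fibre
is birational to a rationally connected variety. Suppose that $Y$ is
$k$-rational of dimension $n\ge1$, and that every locally soluble general fibre
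has {\rm(R)}. Then $X$ has {\rm(R)}.
\end{cor}

\begin{proof}
For $n=1$ this is Theorem \ref{main}. For $n>1$ we may assume that $Y$ is open
in $\bA^n$, and compose with a projection to $\bA^1$. The geometric generic
fibre of the composite is birational to a rationally connected variety by
\cite{GHS}. Its general fibres have (R) by induction on $n$, so Theorem
\ref{main} applies.
\end{proof}

\begin{cor}\label{examples}
Let $n\ge1$. A variety has {\rm(R)} if it is birational to one of the
following:
\begin{itemize}
\item[(i)] the projective space $\bP^n$;
\item[(ii)] the top of a tower $X_r\to\dots\to X_0=\bP^n$ of dominant maps with
rational geometric generic fibres, such that the locally soluble general fibres
of each map are rational over their base fields. This includes iterated bundles
of quadrics of positive dimension and of Severi--Brauer varieties;
\item[(iii)] the variety defined by $N_{L/k(t_1,\dots,t_n)}(x)=P$, where $L$ is
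a finite extension of $k(t_1,\dots,t_n)$ and $P$ is a nonzero rational
function.
\end{itemize}
\end{cor}

\begin{proof}
(i) Apply Corollary \ref{base} to the identity map.

(ii) Omit the maps of relative dimension zero. A locally soluble general fibre
of $X_r\to X_0$ is then the top of a shorter tower over a rational variety of
positive dimension. Use induction on $r$ and Corollary \ref{base}. Quadrics and
Severi--Brauer varieties satisfy the Hasse principle, and are rational when
they have a point.

(iii) By Corollary \ref{base} it suffices to treat a locally soluble variety
$N_{K/k}(x)=a$, with $K$ an \'etale $k$-algebra. Fix $\ell$. By Lemma
\ref{formal}(iii) we may assume that $K$ is split by a Galois $\ell$-extension.
Each factor of $K$ is then a tower of cyclic extensions. The successive norm
maps exhibit the variety as a tower over the rational variety
$y_1\cdots y_m=a$. The locally soluble fibres of each map are rational, by the
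Hasse norm theorem and Hilbert's Theorem 90. If $m=1$ and $K\neq k$, the first
stage is itself such a fibre, and we start the tower there. So (ii) applies.
\end{proof}

\section{Arithmetic consequences}

We now return to the problem of the introduction, and $\Br$ again denotes the
full Brauer group. Property (R) gives the integral Hasse principle for
zero-cycles, together with strong approximation off the archimedean places.

\begin{thm}\label{SA}
Let $U$ be a variety with {\rm(R)}, for instance one of those in Corollary
\ref{examples}, and let $\Omega$ be a bounded Skolem datum on $U$. For the
places $v$ in a finite set $S$, let $\Omega_v$ be partitioned into finitely
many open Galois-stable sets $\Omega_{v,i}$. For every place $v$ let $z_v$ be a
zero-cycle of degree $\delta$ supported on $\Omega_v$, and suppose that
$\sum_v\beta(z_v)=0$ for all $\beta\in\Br(U)$. Then there is an $\Omega$-cycle
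of degree $\delta$ which has the same degree as $z_v$ on each $\Omega_{v,i}$.
\end{thm}

\begin{proof}
We may assume that $S\ne\emptyset$. Taking degrees on the sets $\Omega_{v,i}$
maps the $\Omega$-cycles onto a subgroup of $\bigoplus_{v,i}\Z$. Suppose that
the image of $(z_v)$ is not in this subgroup. Then for some $\ell$ there is a
character $(c_{v,i})$ with values in $\Q_\ell/\Z_\ell$ which vanishes on the
subgroup but not on this image. Put $\phi_v(x)=c_{v,i}\deg x$ on
$\Omega_{v,i}$, and $\phi_v=0$ for $v\notin S$. This is a reciprocity law, and
a class $\beta$ which represents it has $\sum_v\beta(z_v)\ne0$, a
contradiction.
\end{proof}

Taking $\Omega_v=\cU(\overline{\cO}_v)$ solves the local-global problem for any
model $\cU$ of such a variety. (If one of these sets is empty, only $\delta=0$
can occur.) Taking the $\Omega_{v,i}$ to be small neighbourhoods of the points
of $z_v$ gives strong approximation.

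The integers $\delta$ for which a family $(z_v)$ as in Theorem \ref{SA} exists
form a subgroup of $\Z$. It contains the degree of every $\Omega$-point, so it
is nonzero. Let $\delta(\Omega)$ be its positive generator.

\begin{cor}\label{degrees}
Suppose that $U$ has {\rm(R)}, that $\dim U\ge1$, and that $\Omega$ is bounded.
Then every sufficiently large multiple of $\delta(\Omega)$ is the degree of an
$\Omega$-point.
\end{cor}

\begin{proof}
Let $z$ be an $\Omega$-cycle of degree $\delta(\Omega)$, and choose an affine
curve in $U$ through its support. Apply Lemma \ref{approx} to the cycles $jz$,
with $T$ large and $\Sigma_v$ the support of $z$ at $v$. The common degree $e$
of the $e_v$ does not depend on $j$. For $1\le j\le e$ and all large $N$ we
obtain an $\Omega$-point of degree $j\delta(\Omega)+Ne$.
\end{proof}

Skolem's original problem concerns unit values of polynomials at algebraic
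integers. Here is a case in which the Brauer group is easily computed.

\begin{cor}
Let $n\ge3$, and let $f\in\Z[x_1,\dots,x_n]$ be a nonconstant polynomial whose
homogenization and leading form are both nonsingular. Suppose that $f=1$ is
soluble in $\mathbb R$ and in every $\Z_p$. Then for every large $d$ there are
algebraic integers $a_1,\dots,a_n$ which generate a field of degree $d$ and for
which $f(a_1,\dots,a_n)$ is a unit.
\end{cor}

\begin{proof}
Let $\cU=\Spec\Z[x_1,\dots,x_n,1/f]$. The complex affine hypersurface $f=0$ is
smooth and has the homotopy type of a bouquet of spheres of dimension $n-1$, so
it is simply connected. By the residue sequence for $\bA^n$, every class in
$\Br(U)$ is then the sum of a constant class and a class $(\chi,f)$ with
$\chi\in H^1(\Q,\Q/\Z)$. The local solutions of $f=1$ are orthogonal to these.
Hence $\delta(\Omega)=1$ for the datum defined by $\cU$.
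\end{proof}

As a second example, consider the Markoff surfaces
$$x^2+y^2+z^2-xyz=m,\qquad m\in\Z,\quad m\ne0,4.$$
Projection to the $z$-line makes them conic bundles. For infinitely many $m$
there is an integral adelic point orthogonal to the Brauer group but no
solution in $\Z$ (see Loughran and Mitankin \cite{LM}, and
Colliot-Th\'el\`ene, Wei and Xu \cite{CTWX}). By Corollary \ref{degrees},
whenever such an adelic point exists, there are solutions in algebraic integers
which generate fields of every sufficiently large degree.

Among the affine cubic surfaces which Corollary \ref{examples} does not cover
in general are the surfaces $x^3+y^3+z^3=m$. We do not know whether every
rationally connected variety has (R).

\end{document}
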